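\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cJ{\mathcal{J}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\eee}{\mathrm e}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\ve}{\varepsilon}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\supp}{\operatorname{supp}}

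\title[Chaotic dynamics of stable two-solitons]{Chaotic dynamics of strongly interacting\\ stable two-solitons for\\ nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study solutions of $i\partial_tu+\Delta u+f(u)=0$ which stay close to the sum of two distant copies of an orbitally stable ground state. The usual finite-dimensional reduction predicts that, for a pure two-soliton of this kind, the distance between the solitons is eventually increasing and obeys a precise logarithmic law. We show that this prediction can fail. In dimension one, for a generic member of an open set of smooth nonlinearities vanishing near zero, we construct a continuum of pure two-solitons which bounce infinitely many times and violate the logarithmic law.

For $f(u)=|u|^{p-1}u$ in any dimension $d$, with $1+\frac4{d+1}<p<1+\frac4d$ outside a discrete set, we prove that the interaction of two solitons is chaotic, and we construct two-solitons which bounce forever. Each of them is either a pure two-soliton violating the logarithmic law, or a solution which does not resolve into solitary waves.
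\end{abstract}

\maketitle

\section{Introduction}
\subsection{Setting of the problem}
This paper concerns the nonlinear Schr\"odinger equation
\begin{equation}\label{eq:nls}\tag{NLS}
i\partial_tu+\Delta u+f(u)=0,\qquad f(u)=g(|u|^2)u,\qquad u(0)\in H^1(\bR^d).
\end{equation}
With $F(u):=\int_0^{|u|}f(r)\ud r$, the flow preserves
\[
M(u):=\int|u|^2\ud x,\qquad H(u):=\int\Big(\frac12|\nabla u|^2+\frac12|u|^2-F(u)\Big)\ud x .
\]
Let $Q_\omega\in H^1$ be the positive radial solution of $\Delta Q_\omega-\omega Q_\omega+f(Q_\omega)=0$. We write $Q:=Q_1$ and $\wt Q:=\partial_\omega Q_\omega|_{\omega=1}$. Let $\cG$ be the Fr\'echet space of real functions $g\in C^\infty([0,\infty))$ which vanish on $[0,1]$. We always work under one of two hypotheses.
\begin{enumerate}
\item[(P)] $d\ge1$ and $f(u)=|u|^{p-1}u$ with $1<p<1+\frac4d$.
\item[(S)] $d=1$ and $g\in\cG$; the function $F(r)-\frac12r^2$ has a smallest positive zero, which is simple (so $Q_\omega$ exists for $\omega$ near $1$, see \cite{BL}); and $\int Q\wt Q\ud x>0$.
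\end{enumerate}
In both cases $\int Q\wt Q\ud x>0$, and the soliton $\eee^{it}Q$ is orbitally stable.

Given real functions $y_1,y_2,\gamma_1,\gamma_2$ of time, we set
\begin{equation}\label{eq:decomp}
\ve(t):=\eee^{-it}u(t)-\sum_{j=1}^2\eee^{i\gamma_j(t)}Q(\cdot-y_j(t)e_1),\qquad z:=y_2-y_1,\qquad\gamma:=\gamma_2-\gamma_1,
\end{equation}
where $e_1$ is the first basis vector of $\bR^d$. We call $u$ a \emph{pure two-soliton} if these functions can be chosen so that
\[
\lim_{t\to\infty}\|\ve(t)\|_{H^1}=0,\qquad\lim_{t\to\infty}z(t)=\infty .
\]
The two solitons then have the same limit speed and frequency, and their interaction governs the motion.

Nguyen \cite{Ng} constructed such solutions for non-critical powers, with $z(t)\sim2\log t$; see \cite{MR,MN,LY} for related constructions. For generalized Korteweg--de Vries equations with unstable solitons, Jendrej \cite{J} proved that every pure two-soliton with equal limit speeds obeys a logarithmic law. His method later led to complete classifications for kinks of scalar fields \cite{JKL,JL}. In these rigidity results the conserved energy controls both the radiation and the velocities. For stable solitons the energy is indefinite, and this case was left open in \cite{J}.

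\subsection{Formal prediction of two-soliton dynamics}
For large $z$, define
\begin{equation}\label{eq:qk}
q(z):=\int f(Q(x))Q(x-ze_1)\ud x,\qquad\delta(z):=\sqrt{\frac{8q(z)}{M(Q)}},\qquad k:=\sqrt{\frac{M(Q)}{4\int Q\wt Q\ud x}} .
\end{equation}
Then $\delta(z)^2$ is comparable to $z^{-(d-1)/2}\eee^{-z}$. In case (P), scaling gives $k^{-2}=\frac4{p-1}-d$. Neglecting radiation, one finds at leading order (see \cite{KS,GO,ZY})
\begin{equation}\label{eq:formal}
z''=-\delta^2\cos\gamma,\qquad\gamma''=k^2\delta^2\sin\gamma,\qquad\delta'=-\tfrac12\delta z' .
\end{equation}
This system conserves $\frac12(z')^2-\frac1{2k^2}(\gamma')^2-\delta^2\cos\gamma$. Pure two-solitons should correspond to solutions with $z\to\infty$ and $z',\gamma'\to0$. For all such solutions $z$ is eventually increasing, and
\begin{equation}\label{eq:loglaw}
\lim_{t\to\infty}t\,\delta=\sqrt2,
\end{equation}
see Remark~\ref{rem:loglaw}. For $d=1$, this says that $z(t)-2\log t$ has a finite limit. The following are the Schr\"odinger versions of two questions raised in \cite[Remark 1.3 and Problem 2]{J}.

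\begin{problem}\label{pb:1}
Does every pure two-soliton made of stable solitons obey the logarithmic law?
\end{problem}
\begin{problem}\label{pb:2}
Does the reduced system describe the long-time behavior of every pure two-soliton?
\end{problem}

\subsection{Statements of the results}
We call a solution a \emph{$(C,L)$-pair} on a time interval if \eqref{eq:decomp} holds there, with locally Lipschitz parameters, and
\[
z(t)\ge L,\qquad\|\ve(t)\|_{H^1}\le C\delta(z(t)).
\]
Suppose that the times at which $\gamma\in\pi+2\pi\bZ$ are isolated, and that $\gamma$ is strictly monotone near each of them. We group these crossings into maximal runs of consecutive crossings in the same direction. During a run of $n+1$ crossings, the relative phase makes $n$ full turns. The sequence of these numbers $n$, with the zeros omitted, is the \emph{code} of the pair.

In Lemma~\ref{lem:zero} we define an exceptional set $\cE\subset[\sqrt3,\infty)$, which has finitely many points in every bounded interval. Our standing assumption is
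\begin{equation}\label{eq:hyp}
k>1,\qquad k\notin\cE .
\end{equation}
In case (P), it holds for all $p\in(1+\frac4{d+1},1+\frac4d)$ outside a discrete set. For instance, it holds for $d=1$ and every $3<p<4$.

\begin{theorem}\label{thm:forever}
Assume \textup{(P)} or \textup{(S)}, and \eqref{eq:hyp}. For every real $\alpha\ge1$ there exist $C,c>0$ such that, for every sufficiently large $L$, there is a $(C,L)$-pair on $[0,\infty)$ with the following properties.
\begin{enumerate}[(i)]
\item Its code $(n_1,n_2,\dots)$ is infinite, and $|n_1+\dots+n_\ell-\alpha\ell|\le1$ for all $\ell$.
\item There are times $t_1<t_2<\dots$ tending to infinity with $(-1)^i(z(t_{i+1})-z(t_i))\ge c$.
\item $\lim_{t\to\infty}t\,\delta(z(t))=\infty$.
\end{enumerate}
\end{theorem}

Our main result is that these solutions are pure for generic smooth nonlinearities.

\begin{theorem}\label{thm:pure}
There is a dense $G_\delta$ set $\cG_*\subset\cG$ with the following property. Let $g\in\cG_*$ satisfy \textup{(S)} and \eqref{eq:hyp}. Then for every $\alpha\ge1$ equation \eqref{eq:nls} has a pure two-soliton satisfying \textup{(i)--(iii)}. In particular,
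\[
\lim_{t\to\infty}z(t)=\infty\qquad\text{and}\qquad\lim_{t\to\infty}\big(z(t)-2\log t\big)=-\infty .
\]
\end{theorem}

\begin{remark}
The set of $g\in\cG$ satisfying (S) and $1<k<\sqrt3$ is open and nonempty. Indeed, by the implicit function theorem among even functions, $Q$ and $\wt Q$ depend continuously on $f\in C^1_{\rm loc}$. It therefore suffices to cut off $|u|^{5/2}u$ near zero and to rescale the unknown. Thus the answer to Problems~\ref{pb:1} and~\ref{pb:2} is in general negative. The number $\alpha$ does not change under translations and phase rotations, so we obtain a continuum of essentially different pure two-solitons.
\end{remark}

For powers we obtain an alternative. A \emph{local limit} of $u$ is a solution which is a weak limit of $u(t_n+\cdot,x_n+\cdot)$ with $t_n\to\infty$. If $u$ resolves into decoupled solitary waves and radiation, then its nonzero local limits are solitary waves.

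\begin{corollary}\label{cor:alt}
In case \textup{(P)}, each solution constructed in Theorem~\ref{thm:forever} either is a pure two-soliton violating \eqref{eq:loglaw}, or has a nonzero local limit which is not a solitary wave.
\end{corollary}

\begin{remark}
For these powers, the logarithmic law for all pure two-solitons and soliton resolution for all solutions cannot both be true. We expect the first alternative of the corollary to occur, but we have not proved this.
\end{remark}

The starting point for the proofs is the following result about two solitons released from rest.

\begin{theorem}\label{thm:rest}
Assume \textup{(P)} or \textup{(S)}, and \eqref{eq:hyp}. For every integer $\bar n\ge1$ there exist $C,L_0$ such that the following holds. Let $L\ge L_0$, $z_0\ge L+C$, and let $(n_i)_{i\ge1}$ be any sequence in $\{1,\dots,\bar n\}$. Then there is $\gamma_0\in(0,\frac\pi2)$ such that the solution with
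\begin{equation}\label{eq:rest}
u(0)=Q+\eee^{i\gamma_0}Q(\cdot-z_0e_1)
\end{equation}
satisfies one of the following:
\begin{enumerate}[(a)]
\item it is a $(C,L)$-pair on $[0,\infty)$ with code $(n_i)_{i\ge1}$;
\item it is a $(C,L)$-pair on some $[0,T]$ with code $(n_1,\dots,n_\ell)$, where $z(T)\le L+C$ and $\ell\ge(z_0-L)/C-1$.
\end{enumerate}
In particular, every finite sequence of positive integers is the beginning of a code.
\end{theorem}

\begin{remark}
A fractal dependence on $\gamma_0$ for $k>1$ was found numerically by Zhu and Yang \cite{ZY}, and explained by formal asymptotics near $k=1$ in \cite{ZHY}. Holmer and Lin \cite{HL} justified the reduced dynamics on finite time intervals for cubic solitons in equal or opposite phase. For dissipative equations, chaotic motion of pulses was proved by Turaev and Zelik \cite{TZ} using an invariant manifold. No such manifold is available here. For the integrable equation $d=1$, $p=3$, we have $k=1$, and there are explicit bound pairs with periodic modulus.
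\end{remark}

\subsection{Main elements of the proof}
The picture behind the proof is the following. Bounded orbits of \eqref{eq:formal} have negative energy, whereas radiation contributes positively to $H$. A bound pair which radiates therefore becomes more tightly bound. Played backwards, this process shows a pair which absorbs radiation while its size drifts to infinity.

Sections~\ref{sec:coer} and~\ref{sec:mod} show that \eqref{eq:formal} holds with a small relative error, with no restriction on the length of the time interval. The radiation may be as large as the relative velocity. We deal with this by the quadratically corrected momenta of \cite{J}, see also \cite{RS}.

In Section~\ref{sec:ode} we find a topological horseshoe for \eqref{eq:formal} at negative energy. We divide out the scaling and study the boundary of the resulting phase space, as McGehee \cite{McG} and Devaney \cite{Dev} did in celestial mechanics. The horseshoe is expressed through the stretching of paths, in the spirit of \cite{KY}. In this form it survives errors which depend on infinitely many hidden variables.

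Section~\ref{sec:constr} proves Theorems~\ref{thm:rest} and~\ref{thm:forever}. If case (b) of Theorem~\ref{thm:rest} always occurs, we reverse time at $T$ and let $z_0\to\infty$. This is a variant of the compactness method of Merle \cite{Mer} and Martel \cite{Mar}.

In Section~\ref{sec:rad} we prove Theorem~\ref{thm:pure}. If $z$ does not tend to infinity, some local limit is a bound pair which emits no radiation; here we use Duhamel's formula in both time directions, as in \cite{Tao}. The height of one of its solitons must oscillate. We show that this forces radiation once a small, rapidly oscillating term is added to $g$. The principle that oscillating states generically radiate is familiar from the work of Sigal \cite{Sig}.

\subsection{Notation}
We write $(a,b):=\int a\bar b\ud x$ and $\la a,b\ra:=\operatorname{Re}(a,b)$. For complex numbers, $a\cdot b:=\operatorname{Re}(a\bar b)$. The differential $f'(a)$ is a symmetric real-linear map of $\mathbb C$. A prime on a function of time is $\mathrm d/\mathrm dt$. A dot is $\mathrm d/\mathrm d\tau$, where $\mathrm d\tau=\delta\ud t$. We set $\nu:=\min(1,p-1)$. In case (S) all functions are uniformly bounded, and the estimates are to be read with $p=2$.

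For $d\ge2$, all solutions are radial in $(x_2,\dots,x_d)$. We use the standard Cauchy theory \cite{Caz}: local well-posedness in $H^1$, persistence of $H^2$ regularity, and uniqueness of weak solutions bounded in $H^1$. By local compactness, a weak limit of solutions bounded in $H^1$ is again a solution.

\section{Coercivity near a two-soliton}\label{sec:coer}
We recall that $Q$ is asymptotic to a positive multiple of $|x|^{-(d-1)/2}\eee^{-|x|}$, that $\partial_rQ/Q\to-1$, and that $\wt Q$ decays exponentially. Dominated convergence gives the size of $q$ stated above, and $\partial_zq/q\to-1$. The operator $\cL:=-\Delta+1-f'(Q)$ satisfies
\begin{equation}\label{eq:Lid}
\cL\wt Q=-Q,\qquad\cL(ix_1Q)=-2i\partial_1Q .
\end{equation}
Since $\la Q,\wt Q\ra>0$, there is $c>0$ such that for all $\ve\in H^1$
\begin{equation}\label{eq:wein}
\la\cL\ve,\ve\ra\ge c\|\ve\|_{H^1}^2-\frac1c\Big(\la\ve,Q\ra^2+\la\ve,i\wt Q\ra^2+\sum_{l=1}^d\la\ve,x_lQ\ra^2\Big).
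\end{equation}
This is Weinstein's inequality \cite{W}. The non-degeneracy it requires follows from \cite{Kw} in case (P), and from Sturm--Liouville theory in case (S).

Let $R_j:=\eee^{i\gamma_j}Q(\cdot-y_je_1)$, $\wt R_j:=\eee^{i\gamma_j}\wt Q(\cdot-y_je_1)$, and
\[
R:=R_1+R_2,\qquad G:=f(R)-f(R_1)-f(R_2).
\]
In this section and the next, $o(\cdot)$ refers to the limit $z\to\infty$, and $\{j,l\}=\{1,2\}$.

\begin{lemma}\label{lem:inter}
We have $\int|R_1||R_2|\ud x\le\delta^{2-o(1)}$, and
\begin{gather}
\|G\|_{L^2}+\big\||R_j|\,|f'(R)-f'(R_j)|\big\|_{L^2}=o(\delta),\label{eq:int1}\\
\int|R_j|\,|G-f'(R_j)R_l|\ud x=o(\delta^2),\label{eq:int2}\\
H(R)=2H(Q)-q\cos\gamma+o(\delta^2).\label{eq:int3}
\end{gather}
\end{lemma}
\begin{proof}
Let $a:=\min(|R_1|,|R_2|)$ and $b:=\max(|R_1|,|R_2|)$. Then $ab\lesssim\eee^{-z}$, and every positive power of $b$ has a bounded integral. This gives the first claim. By Taylor's formula, the functions in \eqref{eq:int1} are bounded by a multiple of
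\[
ab^\nu\le(ab)^{\frac12+\frac\nu4}b^{\frac\nu2},
\]
which proves \eqref{eq:int1}. Similarly, the integrand in \eqref{eq:int2} and the function
\[
\Xi:=F(R)-F(R_1)-F(R_2)-f(R_1)\cdot R_2-f(R_2)\cdot R_1
\]
are bounded by a multiple of $a^{1+\nu}b\le(ab)^{1+\frac\nu4}b^{\frac\nu2}$. Finally, the equation for $Q$ gives $H(R)=2H(Q)-q\cos\gamma-\int\Xi\ud x$.
\end{proof}

We have $\la\partial_1Q,x_1Q\ra=-M(Q)/2$ and $\la Q,\wt Q\ra\ne0$. Hence, by the implicit function theorem, in a fixed small neighborhood of the set of functions $R$ with $z$ large, there is a unique decomposition \eqref{eq:decomp} with $\ve$ small and
\begin{equation}\label{eq:orth}
\la\ve,i\wt R_j\ra=\la\ve,(x_1-y_j)R_j\ra=0,\qquad j=1,2.
\end{equation}
The phases are defined modulo $2\pi$. The parameters are continuous in $u\in H^1$, and $C^1$ in time along solutions.

Fix a smooth nondecreasing function $\phi$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Set
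\[
\phi_2(x):=\phi\Big(\frac{x_1-(y_1+y_2)/2}{\sqrt z}\Big),\qquad\phi_1:=1-\phi_2 .
\]
The localized masses and momenta are
\[
\mu_j:=\la R_j,\ve\ra+\frac12\la\ve,\phi_j\ve\ra,\qquad\pi_j:=-\la i\partial_1R_j,\ve\ra-\frac12\la i\partial_1\ve,\phi_j\ve\ra .
\]
We normalize their differences by setting
\[
w:=\frac{4k(\mu_2-\mu_1)}{M(Q)\,\delta},\qquad s:=\frac{4(\pi_2-\pi_1)}{M(Q)\,\delta}.
\]
We say that $u$ is \emph{admissible} if
\[
H(u)-2H(Q)+|M(u)-2M(Q)|^{3/2}\le0 .
\]
This condition is preserved by the flow. By Lemma~\ref{lem:inter}, the data \eqref{eq:rest} are admissible when $\gamma_0$ stays in a compact subset of $(0,\frac\pi2)$ and $z_0$ is large.

\begin{lemma}\label{lem:energy}
If $u$ is admissible, $z$ is large enough and $\|\ve\|_{H^1}$ is small enough, then $\|\ve\|_{H^1}\lesssim(1+|w|)\delta$.
\end{lemma}
\begin{proof}
Since $\mathrm DH(R)=-G$, we have
\[
H(u)=H(R)-\la G,\ve\ra+\frac12\la(-\Delta+1-f'(R))\ve,\ve\ra+O(\|\ve\|_{H^1}^{2+\nu}).
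\]
Apply \eqref{eq:wein}, translated and rotated, to $\cos(\frac\pi2\phi_2)\ve$ and to $\sin(\frac\pi2\phi_2)\ve$, and add the results. The localization errors are $o(1)\|\ve\|_{H^1}^2$. With \eqref{eq:orth} and Lemma~\ref{lem:inter}, we obtain
\[
c\|\ve\|_{H^1}^2\le H(u)-2H(Q)+C\big(\delta^2+\mu_1^2+\mu_2^2\big).
\]
Moreover, $M(u)-2M(Q)=2\la R_1,R_2\ra+2(\mu_1+\mu_2)$, so that
\[
\mu_1^2+\mu_2^2\lesssim(1+w^2)\delta^2+|M(u)-2M(Q)|^2 .
\]
As $M(u)-2M(Q)$ is small, admissibility absorbs the last term.
\end{proof}

\section{Modulation near a two-soliton}\label{sec:mod}
In the variables $Y=(\gamma,w,s)$ and the time $\tau$, system \eqref{eq:formal} reads $\dot z=s$ and $\dot Y=V(Y)$, where
\begin{equation}\label{eq:ode}
V(\gamma,w,s):=\Big(kw,\ k\sin\gamma+\frac12ws,\ \frac12s^2-\cos\gamma\Big).
\end{equation}

\begin{proposition}\label{prop:mod}
For every $K>0$ there exist $C>0$ and a continuous decreasing function $\eta$, tending to $0$ at infinity, with the following property. Let $u$ be an admissible solution which is close to a two-soliton at some time. As long as $z$ remains large and $|w|\le K$, the decomposition persists and
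\begin{gather}
\|\ve\|_{H^1}+|y_j'|+|\gamma_j'|\le C\delta,\label{eq:mod1}\\
|\dot z-s|+|\dot Y-V(Y)|\le\eta(z).\label{eq:mod2}
\end{gather}
\end{proposition}
\begin{proof}
Lemma~\ref{lem:energy} and continuity give the persistence and the bound on $\ve$. In particular $s$ is bounded. The computations below are valid for $H^2$ solutions. After integration by parts they involve only $H^1$ quantities, so they extend by approximation. With $\cN:=f(R+\ve)-f(R)$, we have
\begin{equation}\label{eq:dteps}
\partial_t\ve=i(\Delta\ve-\ve+\cN+G)-\partial_tR,\qquad\partial_tR_j=i\gamma_j'R_j-y_j'\partial_1R_j .
\end{equation}
Note that $|\cN-f'(R)\ve|\lesssim|\ve|^{1+\nu}+|\ve|^p$.

\emph{Step 1: positions and phases.} Differentiate \eqref{eq:orth}. When tested against $i\wt R_j$ or $(x_1-y_j)R_j$, the term $\cN+G$ can be replaced by $f'(R_j)\ve$ with an error $o(\delta)$. Using \eqref{eq:Lid}, we get
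\[
\big|\mu_j-\la Q,\wt Q\ra\gamma_j'\big|+\Big|2\pi_j-\frac{M(Q)}2y_j'\Big|\le o(1)\big(\delta+|y_1'|+|y_2'|+|\gamma_1'|+|\gamma_2'|\big).
\]
This proves \eqref{eq:mod1}, as well as $\gamma'=k\delta w+o(\delta)$ and $z'=\delta s+o(\delta)$.

\emph{Step 2: the interaction forces.} Let $\cA$ be either multiplication by $i$ or $\partial_1$. Set $\cA_j:=\frac12(\phi_j\cA+\cA\phi_j)$ and
\[
J:=\la i\cA R_j,\ve\ra+\frac12\la i\cA_j\ve,\ve\ra .
\]
Thus $J=-\mu_j$ in the first case and $J=-\pi_j$ in the second. We claim that
\begin{equation}\label{eq:force}
J'=\la\cA f(R_j),R_l\ra+o(\delta^2).
\end{equation}
The operator $i\cA_j$ is symmetric and $\partial_t\phi_j=O(\delta)$, so
\[
J'=\la i\cA\partial_tR_j,\ve\ra+\la i(\cA R_j+\cA_j\ve),\partial_t\ve\ra+o(\delta^2).
\]
Insert \eqref{eq:dteps}, and consider first the terms containing $\partial_tR$. We have $\la i\cA R_j,\partial_tR_j\ra=0$ and $\la i\cA R_j,\partial_tR_l\ra=o(\delta^2)$. The term $-\la i\cA_j\ve,\partial_tR\ra$ cancels $\la i\cA\partial_tR_j,\ve\ra$ up to $o(\delta^2)$. It follows that
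\[
J'=\la\cA R_j+\cA_j\ve,\Delta\ve-\ve+\cN+G\ra+o(\delta^2).
\]
Integration by parts gives $\la\cA_j\ve,\Delta\ve-\ve\ra=O(\delta^2/\sqrt z)$. Lemma~\ref{lem:inter} gives $\la\cA_j\ve,G\ra=o(\delta^2)$, and also
\begin{align*}
\la\cA R_j,G\ra&=\la\cA f(R_j),R_l\ra+o(\delta^2),\\
\la\cA R_j,\Delta\ve-\ve\ra&=-\la f'(R_j)\cA R_j,\ve\ra=-\la\cA R_j,f'(R)\ve\ra+o(\delta^2).
\end{align*}
It remains to show that
\begin{equation}\label{eq:quad}
\la\cA R_j,\cN-f'(R)\ve\ra+\la\phi_j\cA\ve,\cN\ra=o(\delta^2).
\end{equation}
We have $\|\cA R_j-\phi_j\cA R\|_{L^1\cap L^\infty}\le\delta^{1-o(1)}$. Hence $\cA R_j$ may be replaced by $\phi_j\cA R$, at the cost of $\delta^{2+\nu-o(1)}$. The expression
\[
\cA R\cdot(\cN-f'(R)\ve)+\cA\ve\cdot\cN
\]
vanishes if $\cA=i$, by gauge invariance. If $\cA=\partial_1$, it equals $\partial_1\big(F(R+\ve)-F(R)-f(R)\cdot\ve\big)$. In both cases its integral against $\phi_j$ is $O(\delta^2/\sqrt z)$. This proves \eqref{eq:quad} and \eqref{eq:force}.

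Evaluating the right hand side of \eqref{eq:force}, and using $\partial_zq=-q+o(q)$, we find
\[
\mu_j'=(-1)^jq\sin\gamma+o(\delta^2),\qquad\pi_j'=-(-1)^jq\cos\gamma+o(\delta^2).
\]
In other words, $(\delta w)'=k\delta^2\sin\gamma+o(\delta^2)$ and $(\delta s)'=-\delta^2\cos\gamma+o(\delta^2)$. Since $\dot\delta/\delta=-s/2+o(1)$, we obtain \eqref{eq:mod2}.
\end{proof}

\section{Dynamics of the reduced system}\label{sec:ode}
We now study $\dot Y=V(Y)$. The rescaled energy
\begin{equation}\label{eq:h}
h:=\frac12(s^2-w^2)-\cos\gamma\qquad\text{satisfies}\qquad\dot h=sh .
\end{equation}
The system is invariant under $\gamma\mapsto\gamma+2\pi$ and under $(\gamma,w)\mapsto(-\gamma,-w)$. It is reversible under $(\tau,\gamma,s)\mapsto(-\tau,-\gamma,-s)$. The lines $\{w=0,\ \sin\gamma=0\}$ are invariant, and all other zeros of $w$ are simple.

The equilibria are $(2\pi n,0,\pm\sqrt2)$. The point $(0,0,-\sqrt2)$ is a hyperbolic saddle with a one-dimensional unstable manifold. By \eqref{eq:h}, this manifold lies in $\{h=0\}$. We call its branch starting with $w>0$ the \emph{separatrix}.

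\subsection{Zero energy}
On $\{h=0\}$ we have $\dot s=w^2/2$ and $w^2+4\cos^2\frac\gamma2=s^2+2$. For $|s|<\sqrt2$ and $0<\gamma<2\pi$, introduce an angle $\vartheta$ by
\[
2\cos\tfrac\gamma2=\sqrt{s^2+2}\,\cos\vartheta,\qquad w=\sqrt{s^2+2}\,\sin\vartheta .
\]
Then $\sigma:=\sin\frac\gamma2=\big(1-\frac14(s^2+2)\cos^2\vartheta\big)^{1/2}\ge|\sin\vartheta|$, and $\dot\vartheta=k\sigma+\frac s2\sin\vartheta\cos\vartheta>0$ for $k\ge1$. The orbits thus solve
\begin{equation}\label{eq:scalar}
\frac{\mathrm ds}{\mathrm d\vartheta}=\Psi_k(\vartheta,s):=\frac{(s^2+2)\sin^2\vartheta}{2k\sigma+s\sin\vartheta\cos\vartheta},
\end{equation}
and the zeros of $w$ correspond to $\vartheta\in\pi\bZ$. Since $\Psi_k\gtrsim\sin^2\vartheta$, every solution reaches $s=\sqrt2$ at a finite value of $\vartheta$. If this value lies in $\pi\bZ$, the orbit converges to an equilibrium. Otherwise it enters $\{s>\sqrt2\}$, where $w$ cannot vanish.

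Let $s_k(\vartheta)$ be the separatrix, so $s_k(0+)=-\sqrt2$. Let $\vartheta_k$ be the zero of $s_k$.

\begin{lemma}\label{lem:zero}
The set $\cE:=\{k>1:\vartheta_k\in\frac\pi2\bZ\}$ has finitely many points in every bounded interval, and $\min\cE=\sqrt3$. If $k>1$, then $s_k(\pi)<\sqrt2$. If moreover $k\notin\cE$, the separatrix does not converge to an equilibrium.
\end{lemma}
\begin{proof}
For $s\le0$ we have $\partial_s\sigma\ge0$, so $\partial_s\Psi_k$ is bounded from above. Hence forward uniqueness and comparison hold for \eqref{eq:scalar} in $\{s\le0\}$, including from the initial point $(0,-\sqrt2)$. Since $\Psi_k$ is strictly decreasing in $k$ when $\sin\vartheta\ne0$, the number $\vartheta_k$ is strictly increasing in $k$.

For $k=1$, the separatrix is $s=-\sqrt2\cos\frac\gamma2$, $w=\sqrt2\sin\frac\gamma2$, so $\vartheta_1=\frac\pi2$. For $k=\sqrt3$, the function
\[
I:=w^3+3ws^2+3w\cos\gamma+3\sqrt3\,s\sin\gamma
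\]
satisfies $\dot I=\frac32sI$, and therefore vanishes on the separatrix. Granting that $s_k(\pi)<\sqrt2$, this gives $s_k(\pi)=0$, that is $\vartheta_{\sqrt3}=\pi$.

For $j\in\bZ$ we have $\Psi_k(j\pi-\vartheta,-s)=\Psi_k(\vartheta,s)$. The only solution ending at $(j\pi,\sqrt2)$ is therefore $-s_k(j\pi-\vartheta)$. It coincides with $s_k$ exactly when $\vartheta_k=j\pi/2$. For $k>1$ we have $s_k(\pi/2)<0$, so $s_k$ lies strictly below the solution ending at $(\pi,\sqrt2)$. Thus $s_k(\pi)<\sqrt2$, and all the claims follow.
\end{proof}

\begin{remark}\label{rem:loglaw}
A solution of \eqref{eq:formal} with $z\to\infty$ and $z',\gamma'\to0$ has $h=0$, so $s$ is nondecreasing. It cannot exceed $\sqrt2$, because $(z')^2-2\delta^2$ is nondecreasing when $z'>0$, and tends to zero. The orbit therefore converges to an equilibrium, where $s=\sqrt2$ since $z\to\infty$. Now $(1/\delta)'=s/2$ gives \eqref{eq:loglaw}.
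\end{remark}

\subsection{The return map}
From now on we assume \eqref{eq:hyp}. Up to the symmetries, every simple zero of $w$ in $\{h<0\}$ belongs to the convex set
\[
D:=\{(\gamma,s):0<\gamma<\tfrac\pi2,\ s^2<2\cos\gamma\},
\]
which we view as a subset of $\{w=0\}$. Its boundary consists of the segment $\Gamma_0\subset\{\gamma=0\}$ with endpoints $O^\pm:=(0,\pm\sqrt2)$, and an open arc $\Gamma_1\subset\{h=0\}$. Let $\iota(\gamma,s):=(\gamma,-s)$.

The \emph{swing} of $X\in D\cup\Gamma_1$ is the maximal initial part of its orbit on which $w>0$. Let $n(X)\in\{0,1,\dots,\infty\}$ be the number of multiples of $2\pi$ crossed by $\gamma$ during the swing. This function is lower semicontinuous. We say that $X$ is \emph{returning} if the swing ends at a zero of $w$. The endpoint then has the form $(2\pi(n(X)+1)-\bar\gamma,0,\bar s)$ with $0<\bar\gamma\le\frac\pi2$, and we set $\Pi X:=(\bar\gamma,\bar s)$.

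Returning points form a relatively open set, on which $n$ is locally constant and $\Pi$ is continuous. Let $D_n$ be the set of returning $X\in D$ with $n(X)=n$. By reversibility, $\Pi(D_n)=\iota D_n$.

Let $X_*\in\Gamma_1$ be the point with $s=s_k(\pi)$; it represents the first return of the separatrix. By the analysis of \eqref{eq:scalar}, a point $X\in\Gamma_1$ with $s<-s_k(\pi)$ is returning, with $n(X)=0$. On these points $\Pi$ is increasing in $s$. The orbit of $\iota X_*$ converges to an equilibrium. If $s>-s_k(\pi)$, then $n(X)=\infty$; here we use the first sentence of the next proof.

\begin{lemma}\label{lem:limit}
Let $X\in D$ be non-returning with $n:=n(X)<\infty$, or let $X\in\Gamma_0\setminus\{O^+\}$ and $n:=-1$. If $D\ni X_i\to X$, then $n(X_i)\in\{n,n+1\}$ for large $i$. Moreover:
\begin{enumerate}[(a)]
\item the points $X_i$ with $n(X_i)=n+1$ are returning for large $i$, and $\Pi X_i\to X_*$ along them;
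\item $\Pi X_i\to O^-$ along the returning points with $n(X_i)=n$.
\end{enumerate}
\end{lemma}
\begin{proof}
During a swing in $\{h\le0\}$ we have $\mathrm d(w^2)/\mathrm d\gamma=2\sin\gamma+ws/k$ and $s^2\le w^2+2$, so $(w,s)$ stays bounded as long as $\gamma$ does. If $X\in D$ is as in the statement, then $\gamma$ converges along its orbit. Hence $w\to0$, $\sin\gamma\to0$, and $\cos\gamma\to1$ because $h\le0$. The equation for $s$ gives $s\to\pm\sqrt2$. The limit $\sqrt2$ is excluded by \eqref{eq:h}, since $h\ne0$. So the orbit of $X$ converges to the saddle $(2\pi(n+1),0,-\sqrt2)$. This is also true when $X\in\Gamma_0\setminus\{O^+\}$.

The swing of $X_i$ follows this orbit into arbitrarily small neighborhoods of the saddle. (In the case $n=-1$, note that a swing cannot end while $0<\gamma<\pi$.) It may converge to the saddle, or end at a point tending to the saddle; then $n(X_i)=n$, and we have (b). Otherwise it leaves a fixed neighborhood of the saddle with $w>0$, at a point tending to the translated separatrix. It then follows the separatrix up to its first zero of $w$, which is simple. This gives $n(X_i)=n+1$ and (a).
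\end{proof}

We accordingly put $\Pi X:=X_*$ for $X\in\Gamma_0\setminus\{O^+\}$. If the iterates of $X\in\partial D\setminus\{O^+\}$ avoid $\iota X_*$, let $\ind X$ be the integer $j\ge0$ for which $n(\Pi^jX)=\infty$. Since $k\notin\cE$, the number $m:=\ind O^-\ge1$ is defined, and $\ind X_*=m-1$.

The point $X_0:=(\frac\pi2,0)$ also has an index. Indeed, if its orbit ended at $(j\pi,\sqrt2)$ in \eqref{eq:scalar}, then by symmetry we would have $\vartheta_k=j\pi$. We claim that
\begin{equation}\label{eq:indX0}
m_0:=\ind X_0\le m-1 .
\end{equation}
If $s_k(\pi)>0$, then $m_0=0$. If $s_k(\pi)<0$, then $m_0\le\ind X_*$ by the monotonicity of $\Pi$ on $\Gamma_1$.

A \emph{path from $X$ to $X'$} is a continuous map from an open interval to $D$, having the limits $X$ and $X'$ at its ends.

\begin{lemma}\label{lem:path}
Consider a path from $X\in\partial D$ to $X'\in\partial D$, where $j:=\ind X'<\ind X\le m$. For every $n\ge1$ it has a subpath whose iterates $\Pi^i$ lie in $D_0$ for $0\le i<j$, whose iterate $\Pi^j$ lies in $D_n$, and whose iterate $\Pi^{j+1}$ is a path from $X_*$ to $O^-$.
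\end{lemma}
\begin{proof}
Let $j=0$, and denote the path by $Z(\xi)$. Near its first end, $Z(\xi)\in D_0$. Near its second end, $n(Z(\xi))>n$. Set
\[
b:=\inf\{\xi:n(Z(\xi))>n\},\qquad a:=\sup\{\xi<b:n(Z(\xi))<n\}.
\]
By semicontinuity and Lemma~\ref{lem:limit}, the point $Z(b)$ is non-returning with $n(Z(b))=n$. Thus $a<b$, and $n(Z(\xi))=n$ on $(a,b]$. For the same reasons, $Z(a)$ is non-returning with $n(Z(a))=n-1$. By Lemma~\ref{lem:limit}(a), we have $Z(\xi)\in D_n$ for $\xi>a$ close to $a$, and $\Pi Z(\xi)\to X_*$ as $\xi\downarrow a$. Let $b'\le b$ be the first parameter after $a$ with $Z(b')\notin D_n$. By Lemma~\ref{lem:limit}(b), $\Pi Z(\xi)\to O^-$ as $\xi\uparrow b'$. The interval $(a,b')$ is as required.

Let $j\ge1$. The path lies in $D_0$ near its second end, and we take the maximal terminal subpath contained in $D_0$. By Lemma~\ref{lem:limit}, its image is a path from $\Pi X$ or from $O^-$ to $\Pi X'$. Both possible starting points have index larger than $j-1=\ind\Pi X'$. We conclude by induction.
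\end{proof}

\subsection{A robust horseshoe}
Fix $\bar n\ge1$. For $1\le n\le\bar n$, let
\[
\cB_n:=\{X\in D:\Pi^iX\in D_0\text{ for }0\le i<m-1,\ \Pi^{m-1}X\in D_n\}.
\]
If $X\to O^-$, then $\Pi^{m-1}X$ is eventually in $D_0$. If $X\to X_*$, then $n(\Pi^{m-1}X)\to\infty$. We can therefore choose $r_0>0$ such that the open balls $B(O^-,2r_0)$ and $B(X_*,2r_0)$ are disjoint and meet none of the sets $\cB_n$.

The description of $n$ near $\partial D$ shows that, for $n\ge1$, the closure of $D_n$ meets $\partial D$ at most in $O^+$ and $\iota X_*$. Since $\Pi(D_n)=\iota D_n$, the set
\[
\cK^0:=\overline{\Pi(D_1)\cup\dots\cup\Pi(D_{\bar n})}\setminus\big(B(O^-,r_0)\cup B(X_*,r_0)\big)
\]
is a compact subset of $D$. Choose $r\in(0,r_0)$ such that the closed $r$-neighborhood $\cK$ of $\cK^0$ is contained in $D$.

A \emph{crossing} is a continuous map from a compact interval to $\cK$, with one endpoint in $B(O^-,2r_0)$ and the other in $B(X_*,2r_0)$. A crossing is \emph{strict} if it lies in $\cK^0$ and its endpoints are at distance $r_0$ from $O^-$ and $X_*$ respectively. Every continuous map within distance $r$ of a strict crossing is a crossing.

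\begin{proposition}\label{prop:horse}
Let $1\le n\le\bar n$.
\begin{enumerate}[(a)]
\item The set $\cK_n:=\{X\in\cK\cap\cB_n:\Pi^mX\in\cK^0\}$ is compact. Every crossing has a subarc contained in $\cK_n$ whose image under $\Pi^m$ is a strict crossing.
\item There is a compact segment $\cJ_n\subset D\cap\{s=0\}$ such that $\Pi^i\cJ_n\subset D_0$ for $0\le i<m_0$, $\Pi^{m_0}\cJ_n\subset D_n$, and $\Pi^{m_0+1}\cJ_n$ is a strict crossing.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\cK_n\ni X_i\to X\in\cK$. Suppose that $\Pi^lX$ is non-returning for some first $l<m$. By Lemma~\ref{lem:limit}, a subsequence of $\Pi^{l+1}X_i$ tends to $O^-$ or to $X_*$. Both points have index at least $m-1$. Hence $\Pi^mX_i$ tends to $\partial D$ along this subsequence, contradicting $\Pi^mX_i\in\cK^0$. So the first $m$ returns of $X$ exist, and $X\in\cK_n$ by continuity.

Given a crossing, extend it by straight segments to a path from $O^-$ to $X_*$, and apply Lemma~\ref{lem:path}. The resulting subpath lies in $\cB_n$, so it avoids the added segments. Its image under $\Pi^m$ is a path from $X_*$ to $O^-$ in $\Pi(D_n)$, and such a path contains a strict crossing. This proves (a). For (b), apply Lemma~\ref{lem:path} to the segment from $(0,0)$ to $X_0$, using \eqref{eq:indX0}.
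\end{proof}

A \emph{block} is the orbit segment formed by the first $m$ swings of a point of $\cK_n$, or by the first $m_0+1$ swings of a point of $\cJ_n$. Its \emph{letter} is $n$. The blocks form a compact family, on which $h<0$ and all zeros of $w$ are simple. The crossings of $\gamma\in\pi+2\pi\bZ$ are transversal, since $w^2>2$ there. A swing with $n(X)=n$ contains $n+1$ of them, so the code of a block is its letter.

Gronwall's inequality and transversality now give the following. There exist $\eta_0>0$ and a set
\[
\cC=\{|w|+|s|\le C_0,\ h\le-1/C_0\}
\]
such that every $C^1$ curve with $|\dot Y-V(Y)|\le\eta_0$, starting at the initial point of a block, \emph{completes the block}. By this we mean that it stays in $\cC$, has the same number of simple zeros of $w$ and the same code, and reaches the last of these zeros at a time $\tau\in[1/C_0,C_0]$, at a point within distance $r$ of the endpoint of the block.

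\begin{lemma}\label{lem:osc}
There exist $\Theta,c,\eta_1>0$ with the following property. If a Lipschitz curve in $\cC$ satisfies $|\dot Y-V(Y)|\le\eta_1$ on an interval of length $\Theta$, then $\max s\ge c$ and $\min s\le-c$ on this interval.
\end{lemma}
\begin{proof}
Otherwise compactness yields an exact solution in $\cC$, defined on $\bR$, for which $s$ does not change sign. By \eqref{eq:h}, $s$ is integrable, so the $\omega$-limit set (with $\gamma$ modulo $2\pi$) lies in $\{s=0\}$. An orbit in $\{s=0\}$ must have $\cos\gamma=0$, then $w=0$, then $\sin\gamma=0$. This is impossible.
\end{proof}

\section{Construction of the solutions}\label{sec:constr}
\begin{proof}[Proof of Theorem~\ref{thm:rest}]
Apply Proposition~\ref{prop:mod} with $K=C_0+1$, and take $L$ so large that $\eta(L)\le\min(\eta_0,\eta_1,1)$. During one block, $z$ changes by at most $C_1:=C_0(C_0+1)$. Hence an admissible solution which begins a block with $z\ge L+C_1$ completes it. The final time and state depend continuously on the initial data, because the zeros of $w$ are simple.

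For the data \eqref{eq:rest} we have $\ve(0)=0$, so $Y(0)=(\gamma_0,0,0)$. Let $I_1$ be the interval of those $\gamma_0$ for which $(\gamma_0,0)\in\cJ_{n_1}$. The corresponding solutions are admissible and complete a block with letter $n_1$. By Proposition~\ref{prop:horse}(b), the value of $(\gamma,s)$ at its end, reduced by the symmetries, is a crossing parametrized by $I_1$.

Suppose we have a compact interval $I_\ell$ on which the solutions complete $\ell$ blocks with letters $n_1,\dots,n_\ell$, and end along a crossing. If $z<L+C_1$ at the final time for some $\gamma_0\in I_\ell$, we are in case (b), and $(\ell+1)C_1\ge z_0-L$. If not, Proposition~\ref{prop:horse}(a) gives a compact subinterval $I_{\ell+1}\subset I_\ell$ with the same properties for $\ell+1$.

If the process never stops, take $\gamma_0\in\bigcap_\ell I_\ell$. Since $\delta$ is bounded, the durations of the blocks in the time $t$ are bounded below, and we are in case (a).
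\end{proof}

Let us call a solution \emph{trapped} on an interval if there are Lipschitz functions $y_j,\gamma_j$ and locally Lipschitz functions $w,s$ such that $z\ge L$, $Y\in\cC$, and \eqref{eq:mod1}, \eqref{eq:mod2} hold almost everywhere. This property is invariant under translations, phase rotations and the time reversal $u(t)\mapsto\bar u(-t)$. By the Arzel\`a--Ascoli theorem, it passes to weak limits, provided $y_1$ and $y_2$ are bounded at one time.

\begin{proof}[Proof of Theorem~\ref{thm:forever}]
Take $\bar n:=\lceil\alpha\rceil$ and $n_i:=\lfloor i\alpha\rfloor-\lfloor(i-1)\alpha\rfloor$. Any $\ell$ consecutive terms have a sum within $1$ of $\alpha\ell$. Fix $L$ large. If case (a) of Theorem~\ref{thm:rest} occurs for some $z_0$, we have a trapped solution on $[0,\infty)$ satisfying (i).

Otherwise, let $z_0\to\infty$ along a sequence, and let $u_i$ and $T_i$ be given by case (b). The functions $\bar u_i(T_i-t,\cdot+y_{1,i}(T_i)e_1)$ are trapped solutions on $[0,T_i]$. Their initial distances belong to $[L,L+C]$. They consist of a number of reversed blocks tending to infinity.

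During the first $\ell$ reversed blocks we have $z\le L+C+\ell C_1$. The duration of these blocks in the time $t$ is therefore bounded independently of $i$. Pass to a subsequence along which the solutions converge weakly, the parameters converge locally uniformly, and each letter is eventually constant. The limit is a trapped solution on $[0,\infty)$. The crossings of $\pi+2\pi\bZ$ are uniformly transversal, so its code is the limit of the reversed codes. Thus (i) holds.

Every trapped solution on $[0,\infty)$ satisfies (ii) and (iii), if $L$ is large. Indeed, $\dot s$ is bounded, so Lemma~\ref{lem:osc} and \eqref{eq:mod2} show that $z$ both rises and falls by a fixed amount in every $\tau$-interval of length $\Theta+2$. These intervals have finite length in $t$, because $\dot z$ is bounded. This gives (ii).

For (iii), let $b:=(\delta\sqrt{|h|})^{-1}$, which is comparable to $1/\delta$. By \eqref{eq:h} and \eqref{eq:mod2}, as $z\to\infty$ we have
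\[
\frac{\dot b}b=\frac s2-\frac s2+o(1).
\]
Hence $b'=\delta\dot b$ is bounded, and tends to zero as $b\to\infty$. It follows that $b(t)=o(t)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alt}]
If $z(t)\to\infty$, then $\|\ve\|_{H^1}\le C\delta\to0$. The solution is then pure, and (iii) contradicts \eqref{eq:loglaw}.

Otherwise $z(t_n)$ is bounded for some $t_n\to\infty$. A local limit $v$ centered at $y_1(t_n)e_1$ is then trapped on $\bR$. In $L^2$, the function $|v(t)|$ is within $o(1)$, as $L\to\infty$, of the sum of two copies of $Q$ at distance $z(t)$. This distance varies by at least $c$. So $|v(t)|$ is not a translate of a fixed profile, and $v$ is not a solitary wave.
\end{proof}

\section{Bound pairs radiate}\label{sec:rad}
In this section $d=1$ and $g\in\cG$, so that $f(u)=0$ wherever $|u|\le1$. Let $S(t):=\eee^{it\partial_x^2}$. For dyadic $N\ge8$, let $P_N$ be the Littlewood--Paley projection on $N/2\le|\xi|\le2N$. We write $P_{\ge N}$ for the sum of these projections over frequencies at least $N$, and $P_{<N}:=1-P_{\ge N}$.

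\subsection{Non-radiating solutions}
A \emph{test wave} is a function $\psi(t)=S(t)\psi_0$ with $\widehat\psi_0\in C_c^\infty(\{|\xi|\ge2\})$. It decays rapidly in time in every region $|x|\le C+|t|$. Let $v$ be a solution on $\bR$, bounded in $H^1$, such that $f(v)$ is supported in a region of this form. We call $v$ \emph{non-radiating} if, for all test waves and all $t_0$,
\begin{equation}\label{eq:nonrad}
(v(t_0),\psi(t_0))=i\int_{-\infty}^{t_0}(f(v),\psi)\ud t,\qquad\int_{\bR}(f(v),\psi)\ud t=0 .
\end{equation}

Fix $t$, and suppose that for all $t'$ the support of $f(v(t'))$ lies in $|x-x_*|\le Z+|t-t'|$, where $Z\ge1$. The kernel of $S(t')P_N$ is $O(N(N^2|t'|)^{-A})$ on $|x|\le N|t'|/2$, for every $A$. The first identity in \eqref{eq:nonrad} therefore gives
\begin{equation}\label{eq:duh}
P_Nv(t)=i\int_{t-8Z/N}^tS(t-t')P_Nf(v(t'))\ud t'+O(N^{-A})\quad\text{in }L^2(|x-x_*|\le2Z).
\end{equation}
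The implied constant depends only on $A$ and $\sup_t\|f(v(t))\|_{L^1}$. The same formula holds with $N^{-l}\partial_x^lP_N$ in place of $P_N$.

Fix a countable family of cut-off functions $\beta\in C_c^\infty((1,\infty))$, such that every point of $(1,\infty)$ has arbitrarily small neighborhoods containing the support of some $\beta$ equal to $1$ at that point. Let $K\ge1$ be an integer. We say that $g\in\cG$ is \emph{$(K,\beta)$-silent} if there is a non-radiating solution $v$ such that, with $\rho:=|v|^2$:
\begin{enumerate}[(a)]
\item $\|v(t)\|_{H^1}+\|f(v(t))\|_{L^1}\le K$ for all $t$, and $|v(t,x)|\le1$ for $|x|\ge K+|t|$;
\item the $C^{200}$ norm of $v$ on $\{|t|\le1/K,\ |x|\le K+1\}$ is at most $K$;
\item $\beta(\rho(0,0))=1$, $\partial_x\rho(0,0)=0$ and $|\partial_t\rho(0,0)|\ge1/K$;
\item $|\partial_x\rho(0,x)|\ge|x|/K$ whenever $\operatorname{dist}(\rho(0,x),\supp\beta)\le1/K$.
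\end{enumerate}

\begin{proposition}\label{prop:silent}
For every $K$ and $\beta$, the set of $(K,\beta)$-silent functions is nowhere dense in $\cG$.
\end{proposition}
\begin{proof}
Fix $g_0\in\cG$ and an integer $r\ge1$. For large $\lambda$, put $a:=\lambda^{-r}$. The functions $g_0(\rho)+a\beta(\rho)\cos(\lambda\rho)$ converge to $g_0$ in $C^{r-1}$ as $\lambda\to\infty$. It is therefore enough to show that, for large $\lambda$, no $g\in\cG$ with
\[
\sup_{0\le\rho\le K^2}\big|g(\rho)-g_0(\rho)-a\beta(\rho)\cos(\lambda\rho)\big|\le a\lambda^{-2}
\]
is silent. Suppose that such a $g$ is silent, with the solution $v$. All constants below depend only on $K,\beta,g_0,r$, and on the arbitrary exponent $A$ where it appears. We have
\begin{equation}\label{eq:split}
f(v)=f_0(v)+aW+O(a\lambda^{-2}),\qquad f_0(v):=g_0(\rho)v,\qquad W:=\beta(\rho)\cos(\lambda\rho)v .
\end{equation}
For $|t|\le1$, all the terms are supported in $|x|\le Z:=K+1$. Let $I:=[-2Z,2Z]$.

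\emph{Step 1: localization of $W$.} Let $\chi\in C_c^\infty(\bR)$ equal $1$ on $[-1,1]$. Set $\ell_N:=\lambda^{0.03}\max(\lambda^{-1/2},N/\lambda)$. For $|t|\le\lambda^{-0.48}$ and $N\le\lambda$, we claim that
\begin{equation}\label{eq:loc}
\big\|P_N\big((1-\chi(\cdot/\ell_N))W(t)\big)\big\|_{L^2}\lesssim\lambda^{-3}.
\end{equation}
By (b) and (d), we have $|\partial_x\rho|\gtrsim|x|$ on the support of this function. For $|\xi|\le2N$, the phases $\pm\lambda\rho-\xi x$ thus have derivatives of size at least $c\lambda|x|$. Each integration by parts in the Fourier transform gains a factor $C(\lambda x^2)^{-1}\le C\lambda^{-0.06}$. By (b), we can integrate often enough to obtain \eqref{eq:loc}.

\emph{Step 2: the high frequencies of $v$.} Let $N_0:=\lambda^{0.49}$, $n:=3r+3$ and $N_i:=N_0\lambda^{i/(200n)}$. For $0\le i\le n$, set
\[
T_i:=\sup\big\{\|P_{\ge N_i}v(t)\|_{L^2(I)}:|t|\le2^{-i}\lambda^{-0.48}\big\}.
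\]
Let $\zeta\in C_c^\infty(I)$ equal $1$ on $[-Z,Z]$, so that $f_0(v)=\zeta f_0(v)$. The function $\zeta f_0(P_{<N_i}v)$ has $H^A$ norm $O(N_i^A)$, and $f_0$ is locally Lipschitz. Hence
\begin{equation}\label{eq:f0}
\|P_Nf_0(v(t))\|_{L^2}\lesssim T_i+(N_i/N)^A\qquad\text{for }|t|\le2^{-i}\lambda^{-0.48}.
\end{equation}

We insert \eqref{eq:split} in \eqref{eq:duh}, for $N\ge N_{i+1}$ and $|t|\le2^{-i-1}\lambda^{-0.48}$. The contribution of $aW$ is always $O(a/N)$. For $N\le\lambda$ we also use \eqref{eq:loc} and the Strichartz estimate from $L^{4/3}_tL^1_x$ to $L^\infty_tL^2_x$; they bound it by $Ca(N^{-3/4}\ell_N+\lambda^{-3})$. We use the first bound for $N\ge\lambda^{4/5}$ and the second for $N_0\le N\le\lambda^{4/5}$. The sum over $N$ is then at most
\[
Ca\big(\lambda^{-0.8}+\lambda^{-0.77}+\lambda^{-0.47}N_0^{-3/4}\big)\lesssim a\lambda^{-0.77}.
\]
Taking $A$ large in \eqref{eq:duh} and \eqref{eq:f0}, we obtain $T_{i+1}\lesssim N_0^{-1}T_i+a\lambda^{-0.77}$. Since $T_0\lesssim1$ and $N_0^{-n}\le a/\lambda$, it follows that
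\begin{equation}\label{eq:Tn}
T_n\lesssim a\lambda^{-0.77},\qquad\text{where }N_n=\lambda^{0.495}.
\end{equation}

\emph{Step 3: the emitted wave.} Let $b:=\partial_t\rho(0,0)$ and $b':=\frac12\partial_x^2\rho(0,0)$. By (b)--(d), $|b|$ and $|b'|$ lie in a fixed compact subset of $(0,\infty)$. Choose $\theta\in C_c^\infty((0,\infty))$, depending only on $K$, with $\theta(\sqrt{|b|})=1$. Set
\[
\psi(T,X):=\int\eee^{i(\xi X-\xi^2T)}\theta(\xi)\ud\xi,\qquad\psi_\lambda(t,x):=\psi(\lambda t,\sqrt\lambda\,x).
\]
Then $\psi_\lambda$ is a test wave of frequency comparable to $\sqrt\lambda$, and $\|\psi_\lambda(t)\|_{L^2}\lesssim\lambda^{-1/4}$. We evaluate $\int(f(v),\psi_\lambda)\ud t$.

The times $|t|\ge C\lambda^{-1/2}$ contribute $O(\lambda^{-A})$, for a suitable $C$ and every $A$. On the remaining interval, \eqref{eq:f0} and \eqref{eq:Tn} show that $f_0(v)$ contributes $O(\lambda^{-3/4}a\lambda^{-0.77})=o(a\lambda^{-3/2})$. The last term in \eqref{eq:split} contributes less. By \eqref{eq:loc}, we may replace $W$ by $\chi(x/\ell)W$, with $\ell$ comparable to $\lambda^{-0.47}$.

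Pass to the variables $(T,X)=(\lambda t,\sqrt\lambda\,x)$. The cut-off restricts $X$ to $|X|\lesssim\lambda^{0.03}$, and $\psi$ is then negligible unless $|T|\lesssim\lambda^{0.03}$. In this region
\[
\lambda\rho=\lambda\rho(0,0)+bT+b'X^2+O(\lambda^{-0.41}),\qquad\beta(\rho)v=v(0,0)+O(\lambda^{-0.47}).
\]
With $\chi_\lambda(X):=\chi(X/(\sqrt\lambda\,\ell))$, we deduce that
\[
\frac{\lambda^{3/2}}a\int(f(v),\psi_\lambda)\ud t=v(0,0)\iint\chi_\lambda\cos\big(\lambda\rho(0,0)+bT+b'X^2\big)\,\bar\psi\ud T\ud X+o(1).
\]
Now $\int\eee^{i|b|T}\bar\psi\ud T=0$, whereas $\int\eee^{-i|b|T}\bar\psi\ud T=\pi|b|^{-1/2}\eee^{-i\sqrt{|b|}X}$. The remaining integral in $X$ is a Fresnel integral, of modulus $\sqrt{\pi/|b'|}+o(1)$. Since $|v(0,0)|>1$, the right hand side is bounded away from zero. This contradicts \eqref{eq:nonrad}.
\end{proof}

\subsection{End of the proof}
\begin{proof}[Proof of Theorem~\ref{thm:pure}]
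Let $\cG_*$ be the complement of the union, over all $K$ and $\beta$, of the closures of the sets of $(K,\beta)$-silent functions. By Proposition~\ref{prop:silent} and Baire's theorem, it is a dense $G_\delta$ set.

Let $g\in\cG_*$ satisfy (S) and \eqref{eq:hyp}. Let $u$ be the trapped solution constructed in Theorem~\ref{thm:forever}, with $L$ large. We must show that $z(t)\to\infty$. Suppose instead that $z(t_n)$ is bounded for some $t_n\to\infty$. Let $v$ be a weak limit of $u(t_n+\cdot,y_1(t_n)+\cdot)$. It is trapped on $\bR$. For both $u$ and $v$ we have $|y_j'|\le1$, and the modulus is at most $1$ outside a fixed neighborhood of $\{y_1(t),y_2(t)\}$. We show that $g$ is silent, which is a contradiction.

\emph{Step 1: $v$ is non-radiating.} Given a test wave $\psi$, set $\psi_n(t,x):=\psi(t-t_n,x-y_1(t_n))$. Then $\psi_n(0)\rightharpoonup0$ in $L^2$. Since $z(t_n)$ is bounded, $|(f(u),\psi_n)|\lesssim(1+|t-t_n|)^{-2}$ uniformly in $n$. Duhamel's formula on $[0,t_n+t_0]$ and dominated convergence give the first identity in \eqref{eq:nonrad}. If $u_+$ is a weak limit point of $S(-t)u(t)$ as $t\to\infty$, then
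\[
i\int_0^\infty(f(u),\psi_n)\ud t=(u_+-u(0),\psi_n(0))\to0 .
\]
This gives the second identity.

\emph{Step 2: regularity.} From now on, the parameters and $\ve$ are those of $v$. Apply \eqref{eq:duh} with $x_*=y_1(t)$ and $Z=2z(t)$; on the interval of integration, $z(t')\le5z(t)$. This formula gains any fraction of a derivative less than one, at the cost of a factor $Cz(t)$. By induction and the composition estimates in Sobolev spaces, for every $l$ we obtain
\[
\|v(t)\|_{H^l(|x-y_1(t)|\le3z(t))}\le C_l\,z(t)^{C_l},
\]
with constants independent of $L$. By the equation, $v$ is smooth in $(t,x)$ on this region. By finitely many further applications of \eqref{eq:duh} with larger $Z$, it is smooth on every compact set.

Interpolating with $\|\ve\|_{H^1}\lesssim\eee^{-z/2}$, we see that $\ve(t)$ is small in $C^2$ on the above region when $L$ is large. Hence $\rho(t,\cdot)=|v(t,\cdot)|^2$ has exactly two critical points in $\{\rho\ge1\}$. They are non-degenerate maxima, at distance $o(1)$ from $y_1(t)$ and $y_2(t)$. Their values $A_1(t),A_2(t)>1$ are smooth functions of time.

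\emph{Step 3: $A_2-A_1$ is not constant.} Since $\ve$ is H\"older continuous with norm $O(\delta)$, we have
\[
A_j=Q(0)^2+2Q(0)\,e_j+o(\delta),\qquad e_j:=\operatorname{Re}\big(\eee^{-i\gamma_j}\ve(t,y_j)\big).
\]
Let $\cJ\in H^1$ be the real, even function such that $\cL\cJ$ is the Dirac mass at $0$. It decays exponentially, and $\la Q,\cJ\ra=-\wt Q(0)$ by \eqref{eq:Lid}. Testing \eqref{eq:dteps} against $i\eee^{i\gamma_j}\cJ(\cdot-y_j)$ gives
\[
\frac{\mathrm d}{\mathrm dt}\big\la\ve,i\eee^{i\gamma_j}\cJ(\cdot-y_j)\big\ra=-e_j+\wt Q(0)\gamma_j'+o(\delta).
\]
On every interval $[t',t'']$ of bounded length in $\tau$, we therefore have, as $L\to\infty$,
\[
\int_{t'}^{t''}(A_2-A_1)\ud t=2Q(0)\wt Q(0)\big(\gamma(t'')-\gamma(t')\big)+o(1).
\]
Differentiating $\frac\omega2Q_\omega(0)^2=F(Q_\omega(0))$ shows that $\wt Q(0)\ne0$. The relative phase of $u$ alternately increases and decreases by at least $\pi$, on intervals of uniformly bounded length in $\tau$. The same is then true for $v$. Thus $A_2-A_1$ takes both signs.

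Consequently there are $t_0$ and $j$ such that $A_1(t_0)\ne A_2(t_0)$ and $A_j'(t_0)\ne0$. Translate $t_0$ and the position of the $j$-th maximum to the origin. Then $\partial_t\rho(0,0)=A_j'(t_0)$. Choose $\beta$ equal to $1$ at $A_j(t_0)$, with support not containing the other critical value. Conditions (a)--(d) hold for large $K$, so $g$ is silent.

This contradiction shows that $z(t)\to\infty$, and hence $\|\ve(t)\|_{H^1}\to0$. Since $\delta^2$ is comparable to $\eee^{-z}$, property (iii) says that $z(t)-2\log t\to-\infty$.
\end{proof}

\end{document}
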